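\documentclass[11pt, reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Zp}{\mathbb{Z}_p}
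\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Fpb}{\overline{\mathbb{F}}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\Db}{\overline{D}}
\newcommand{\Dcris}{D_{\mathrm{cris}}}

\title{Finite flatness for mod $p$ Siegel modular forms of weight two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p \ge 5$, and let $f$ be a mod $p$ Siegel cuspidal eigenform of genus two, weight two and level prime to $p$, with irreducible Galois representation. We prove that if $f$ is non-ordinary, then this representation is finite flat at $p$, up to duality. The same holds for ordinary $f$, unless all its Fourier coefficients of discriminant divisible by $p$ vanish. We do not assume that $f$ lifts to characteristic zero. This is the analogue for abelian surfaces of the unramifiedness theorem in weight one. The proof turns the action of $T_p$ in weight $p+1$ into a non-constant family of Wach modules, and shows that such a family forces flatness.
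\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper proves local-global compatibility at $p$ for non-ordinary mod $p$ Siegel modular forms of weight two. This is the weight attached to abelian surfaces, and the earlier results for forms that need not lift concern the ordinary case. We begin with the corresponding statement for elliptic modular forms. Throughout, $p \ge 5$ is a prime.

\subsection{Modular forms of weight one}
A mod $p$ eigenform of weight one need not lift to characteristic zero in weight one. Its Galois representation is constructed by multiplying by the Hasse invariant and lifting in weight $p$. The following theorem is therefore not visible from the construction.

\begin{theorem}[\cite{Edi, Wie}, see also \cite{CG18}] \label{thm:wt-one}
The Galois representation of a mod $p$ cuspidal eigenform of weight one and level prime to $p$ is unramified at $p$.
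\end{theorem}

Wiese's proof is by \emph{doubling}. A weight one eigenform gives two forms of weight $p$, and $T_p$ acts on their span by an invertible, non-scalar matrix. The Galois representation then has an unramified quotient line in two different ways, and so is unramified. The argument depends on the fact that all forms of weight one are ordinary.

\subsection{Mod $p$ Siegel modular forms}
Fix a level $n \ge 3$ prime to $p$. Let $S_w(\Fpb)$ be the space of geometric Siegel cusp forms of genus two, scalar weight $w$ and full level $n$. A form $f$ has Fourier coefficients $a_f(Q)$ indexed by binary quadratic forms $Q$, where $a_f(Q)$ records the coefficient at every zero-dimensional cusp. By an \emph{eigenform} we mean an eigenvector for the Hecke operators away from $np$. An eigenform $f \in S_2(\Fpb)$ has a semisimple Galois representation
\[
\rb_f : G_\Q \longrightarrow \GL_4(\Fpb),
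\]
constructed by lifting in weight $p+1$.

In weight two, the Hecke polynomial at $p$ reduces modulo $p$ to
\[
X^2(X^2 - T_pX + T_p')
\]
for two operators $T_p, T_p'$ on $S_2(\Fpb)$, see \S\ref{sect:hecke}. For an abelian surface, the quadratic factor would be the characteristic polynomial of the Hasse--Witt matrix. Accordingly, we call $f$ \emph{non-ordinary} if it is killed by a power of $T_p'$.

\subsection{Local-global compatibility in weight two}
Call a representation $G_{\Qp} \to \GL_4(\Fpb)$ \emph{flat} if it has a crystalline lift with Hodge--Tate weights $(0,0,1,1)$. By \cite{Bre}, the dual of such a lift is the Tate module of a $p$-divisible group. Hence the dual of a flat representation comes from a finite flat group scheme over $\Zp$. The expected analogue of Theorem \ref{thm:wt-one} is as follows.

\begin{conjecture} \label{conj}
If $f \in S_2(\Fpb)$ is an eigenform and $\rb_f$ is irreducible, then $\rb_f|_{G_{\Qp}}$ is flat.
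\end{conjecture}

This is one direction of the weight part of Serre's conjecture in weight two. It is also the residual case of the compatibility that one needs in order to apply the method of \cite{CG18} to abelian surfaces with arbitrary good reduction at $p$.

\subsection{The work of Calegari--Geraghty}
Calegari and Geraghty \cite{CG20} prove local-global compatibility for ordinary forms. They assume that the roots $\alpha, \beta$ of $X^2 - T_pX + T_p'$ are non-zero and satisfy
\[
(\alpha^2-1)(\beta^2-1)(\alpha-\beta)(\alpha^2\beta^2-1) \neq 0.
\]
Under their hypotheses they treat the whole torsion Hecke algebra, and also vector-valued weights. Boxer--Calegari--Gee--Pilloni \cite{BCGP} give a geometric doubling argument for ordinary forms over totally real fields, building on \cite{Pil}. Both papers obtain their Galois-theoretic information from the ordinary filtration, which is not available for non-ordinary forms.

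\begin{remark}
For Hilbert modular forms of partial weight one, the corresponding question was formulated by Diamond--Sasaki \cite{DS} and is studied by Kansal--Levin--Savitt \cite{KLS}. There one intersects the crystalline loci attached to several regular weights. We use only the weight $p+1$, together with the action of $T_p$ in that weight.
\end{remark}

\subsection{Main result}
The following is part of Theorem \ref{thm:main}.

\begin{theorem} \label{thm:intro}
Let $f \in S_2(\Fpb)$ be an eigenform with $\rb_f$ irreducible. Suppose that $f$ is non-ordinary, or that $a_f(Q) \ne 0$ for some $Q$ with $p \mid \disc Q$. Then $\rb_f|_{G_{\Qp}}$ is flat.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item Conjecture \ref{conj} thus holds for every non-ordinary form, with no genericity or large image hypothesis. For ordinary forms, Theorem \ref{thm:main} needs only that $\alpha\beta$ is not $\pm 1$ times the eigenvalue of the diamond operator $\langle p \rangle$. In particular it allows $\alpha = \beta$ under this condition.
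\item We do not prove Conjecture \ref{conj} in full. The case left open is that of forms for which $a_f(Q) = 0$ whenever $p \mid \disc Q$ and $T_p'^2 f= \langle p\rangle^2 f$. Theta series of binary forms with coefficient $\det$ can have this vanishing property, but their Galois representations are reducible. We do not know whether it can occur with $\rb_f$ irreducible.
\item The theorem concerns $\rb_f$. We make no claim about its deformation to the torsion Hecke algebra.
\item We use the standard properties of Galois representations in weight $p+1$, recalled in Theorem \ref{thm:galois}. In this generality they rest on Arthur's classification for $\GSp_4$, see \cite{GT}, on which \cite{CG20} and \cite{BCGP} also rely.
\end{enumerate}
\end{remark}

\subsection{The local theorem}
Let $R$ be the Hecke algebra away from $np$ in weight $p+1$, localized at the eigensystem of $f$. It carries a crystalline representation with Hodge--Tate weights
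\[
\mathbf{h} = (0,\ p-1,\ p,\ 2p-1),
\]
and $T_p$ is the trace of the crystalline Frobenius. This trace can be read off from the Wach module. If $T_p \notin R$, then the Wach modules at the points of $R[1/p]$ cannot be assembled into a free module over $R$. We deduce that the $(\varphi,\Gamma)$-module of $\rb_f$ contains either two different lattices of type $\mathbf{h}$, or a non-trivial first order deformation of one.

We then study the largest lattice contained in this family and the smallest lattice containing it. A mod $p$ Sen operator leaves very few possibilities for their elementary divisors. If one member of the family is non-ordinary, we construct a lattice with elementary divisors $(1,1,v,v)$ in each case that can occur. Such a lattice lifts to characteristic zero. This is the new part of the argument, and it replaces the use of the ordinary filtration.

\subsection{Tripling}
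The global input is the identity
\[
(U^2 - UT_p + T_p')f = \langle p \rangle \sum_Q \Big(\frac{\disc Q}{p}\Big) a_f(Q)\, q^Q,
\]
where $U$ denotes $T_p$ in weight $p+1$. The right-hand side is a non-zero form of weight $p+1$ that is killed by $U$. This extra form was found in the ordinary setting by Calegari--Geraghty, who speak of \emph{tripling} \cite{CG20}. It supplies the non-ordinary lattice that we need. It also shows that $T_p \in R$ would force $U$ to vanish on the whole eigenspace, which the hypotheses of Theorem \ref{thm:intro} exclude.

\subsection{Contents of the paper}
In \S\ref{sect:wach} we recall the theory of Wach modules. In \S\ref{sect:lattices} we study lattices in a mod $p$ $(\varphi,\Gamma)$-module and give two criteria for flatness. The local result, Theorem \ref{thm:local}, is proved in \S\ref{sect:families}. In \S\ref{sect:siegel} we establish the required facts about Fourier expansions, for arbitrary level and without an ordinarity hypothesis. The two parts are combined in \S\ref{sect:main}.

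\subsection{Notation}
\subsubsection{Coefficients}
We fix an isomorphism $\overline{\Q}_p \cong \C$. We let $E/\Qp$ be a finite extension, enlarged when necessary, with ring of integers $\cO$, uniformizer $\varpi$ and residue field $\F$.

\subsubsection{Galois representations}
The cyclotomic character $\chi$ has Hodge--Tate weight $-1$. Frobenius elements are geometric.

\subsubsection{Frobenius}
The operator $\varphi$ is always linear over the coefficient ring. For a lattice $L$ in a $\varphi$-module, $\varphi^*L$ is the lattice generated by $\varphi(L)$.

\section{Wach modules} \label{sect:wach}

\subsection{The base ring}
Write $\Gal(\Qp(\mu_{p^\infty})/\Qp) = \Delta \times \Gamma$ with $\Delta \cong \F_p^\times$. Let $\gamma \in \Gamma$ be the generator with $\chi(\gamma) = 1+p$. As usual, $\varphi$ and $g \in \Delta\times\Gamma$ act on $\Zp[[\pi]]$ by sending $1+\pi$ to $(1+\pi)^p$ and $(1+\pi)^{\chi(g)}$. We work with the ring of $\Delta$-invariants, which is $\Zp[[v]]$ for
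\[
v = -p + \sum_{a \in \F_p}(1+\pi)^{[a]}.
\]
Put $\xi = p+v$ and $\delta = \gamma(v)/v - 1$. Up to units, $v$ is $\pi^{p-1}$ and $\xi$ is $\varphi(\pi)/\pi$, see \cite{Fon, Wac}. Hence
\begin{equation} \label{eq:phi-v}
\varphi(v) \in v\xi^{p-1}\Zp[[v]]^\times, \qquad \varphi(v) \equiv v^p \bmod p.
\end{equation}
The element $\gamma$ preserves $(\xi)$ and acts trivially on $\Zp[[v]]/\xi = \Zp$, so $\xi$ divides $\delta$. The constant term of $\delta$ is $(1+p)^{p-1}-1$. Therefore
\begin{equation} \label{eq:delta}
\delta/\xi \equiv -1 \bmod (p,v).
\end{equation}

Let $\cE$ be the $p$-adic completion of $\Zp((v))$. For a finite $\cO$-algebra $A$, put $\cE_A = A \otimes_{\Zp}\cE$. Fontaine's functor $D$ \cite{Fon} is an equivalence from continuous representations of $G_{\Qp}$ on finite free $A$-modules to \'etale $(\varphi,\Gamma)$-modules that are free over $\cE_A$. It respects tensor products, duals and extension of coefficients. A \emph{lattice} in such a module is the $A[[v]]$-span of an $\cE_A$-basis.

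\subsection{Crystalline representations}
A \emph{Wach module} over $\cO$ is a finite free $\cO[[v]]$-module $N$ with commuting continuous semilinear actions of $\varphi$ and $\Gamma$, such that $(\gamma-1)N \subseteq vN$ and $N/\varphi^*N$ is killed by a power of $\xi$.

\begin{theorem}[{Berger \cite{Ber04}, see also \cite[\S1]{Ber12}}] \label{thm:berger}
Let $T$ be a representation of $G_{\Qp}$ on a finite free $\cO$-module. Then $T[1/p]$ is crystalline with non-negative Hodge--Tate weights $h_i$ if and only if some lattice $N \subseteq D(T)$ is a Wach module. In this case $N$ is unique, and:
\begin{enumerate}[(i)]
\item the elementary divisors of $\varphi^*N \subseteq N$ over $\cO[[v]][1/p]$ are the $\xi^{h_i}$;
\item $(N/vN)[1/p] \cong \Dcris(T[1/p])$ as $\varphi$-modules;
\item the eigenvalues of $\gamma$ on $N/\xi N$ are the $(1+p)^{-h_i}$.
\end{enumerate}
\end{theorem}

Berger works over $\cO[[\pi]]$. His modules have $\Delta$-invariant bases, because $\Delta$ has order prime to $p$ and acts trivially modulo $\pi$. Taking invariants gives the statement above.

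\section{Lattices in characteristic $p$} \label{sect:lattices}

Fix $\rb : G_{\Qp} \to \GL_4(\F)$, and put $\Db = D(\rb)$. The \emph{weights} of a lattice $L \subseteq \Db$ are the integers $r_1 \le \dots \le r_4$ such that $\varphi^*L$ has basis $v^{r_i}e_i$ for some basis $e_i$ of $L$. The \emph{colength} of $L' \subseteq L$ is $\dim_\F L/L'$. If it equals $j$, then $\varphi^*L'$ has colength $pj$ in $\varphi^*L$, so
\begin{equation} \label{eq:sum}
\sum r_i(L') = \sum r_i(L) + (p-1)j.
\end{equation}

\subsection{The Sen operator}
Modulo $p$ we have $\delta \equiv -v \bmod v^2$ and $\varphi(\delta) = \delta^p$. The operator $\nabla = \delta^{-1}(\gamma-1)$ therefore satisfies
\begin{gather}
\nabla(sx) = \gamma(s)\nabla x + \nabla(s)x, \qquad \nabla(v^i) \equiv iv^i \bmod v^{i+1}, \label{eq:leibniz} \\
\nabla\varphi = \delta^{p-1}\varphi\nabla, \label{eq:commute}
\end{gather}
for $s \in \F((v))$ and $x \in \Db$. A lattice $L$ is \emph{stable} if $\nabla L \subseteq L$. Then $\nabla$ induces a linear operator $\Theta$ on $\overline{L} = L/vL$, and we write $P_L(X)$ for its characteristic polynomial. By \eqref{eq:leibniz}, $v^iL$ is also stable, with operator $\Theta + i$.

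The next lemma is an elementary analogue of the constraints on reductions of crystalline Breuil--Kisin modules found in \cite{BGK, GL}.

\begin{lemma} \label{lem:sen}
If $L$ is stable with weights $r_i$, then $P_L(X) = \prod_i (X + r_i)$.
\end{lemma}
\begin{proof}
By \eqref{eq:commute}, $\varphi^*L$ is stable with $\Theta = 0$. So $\nabla$ acts as $-r$ on $v^{-r}\varphi^*L/v^{1-r}\varphi^*L$. The images of the lattices $L \cap v^{-r}\varphi^*L$ form an increasing $\Theta$-stable filtration of $\overline{L}$. Its $r$-th graded piece is a subquotient of $v^{-r}\varphi^*L/v^{1-r}\varphi^*L$, and its dimension is the number of weights equal to $r$.
\end{proof}

\begin{lemma} \label{lem:modify}
Let $L' \subseteq L$ be stable lattices, and let $P_W$ be the characteristic polynomial of $\nabla$ on $W = L/L'$. Then
\[
P_W(X)\,P_{L'}(X) = P_L(X)\,P_W(X-1).
\]
The same holds for stable lattices in $\Db \otimes B$, for a finite $\F$-algebra $B$, provided that $W$ is killed by $v$ and is free over $B$.
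\end{lemma}
\begin{proof}
Compute the characteristic polynomial of $\nabla$ on $L/vL'$ using the two intermediate lattices $L'$ and $vL$. Multiplication by $v$ identifies $W$ with $vL/vL'$. By \eqref{eq:leibniz}, it turns $\nabla$ into $\nabla+1$ on each graded piece of the $v$-adic filtration.
\end{proof}

If $L$ has non-negative weights, let $F$ be the endomorphism of $\overline{L}$ induced by $\varphi$. Put
\[
\Fil L = \{x \in L : \varphi x \in vL\}.
\]
Both the rank of $F$ and the colength of $\Fil L$ equal the number of zero weights.

\begin{lemma} \label{lem:fil}
Let $L$ be a stable lattice whose weights are non-negative and congruent to $0$ or $-1$ modulo $p$. Then $\varphi(\Fil L) \subseteq v^{p-1}L$.
\end{lemma}
\begin{proof}
Suppose that $x \in L$ and $\varphi x = v^iy$, with $y \in L \setminus vL$ and $0 < i < p-1$. By \eqref{eq:commute} we have $\nabla\varphi x \in v^{p-1}L$, so $(\Theta+i)\overline{y} = 0$. But by Lemma \ref{lem:sen} the eigenvalues of $\Theta$ lie in $\{0,1\}$.
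\end{proof}

\subsection{Two criteria for flatness}
The first criterion is a special case of the theory in \cite{Wac}. We include the short proof.

\begin{proposition} \label{prop:height-one}
If $\Db$ contains a stable lattice $M$ with weights $(0,0,1,1)$, then $\rb$ is flat.
\end{proposition}
\begin{proof}
Choose a basis of $M$ whose last two vectors lie in $\Fil M$. The matrix of $\varphi$ is then $\overline{C}\diag(1,1,v,v)$ with $\overline{C} \in \GL_4(\F[[v]])$. Lift $\overline{C}$ to $C \in \GL_4(\cO[[v]])$, and put $\Phi = C\diag(1,1,\xi,\xi)$.

A matrix $G$ defines an action of $\gamma$ that commutes with $\Phi$ exactly when $G = \Phi\varphi(G)\gamma(\Phi)^{-1}$. Since $\gamma(\xi)/\xi = 1 + v\delta/\xi$, the matrix $\Phi\gamma(\Phi)^{-1}$ is integral and congruent to $1$ modulo $v$. Write $G = 1+vG_1$. By \eqref{eq:phi-v}, the equation takes the form
\[
G_1 = C_0 + \xi^{p-2}C_1\varphi(G_1)C_2
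\]
with $C_0, C_1, C_2 \in M_4(\cO[[v]])$. The right-hand side is a $(\varpi,v)$-adic contraction. So there is a unique solution over $\cO[[v]]$, and a unique solution over $\F[[v]]$. The matrix of $\gamma$ on $M$ gives the latter, because $M$ is stable.

The resulting action of $\gamma$ on $\cO[[v]]^4$ is unipotent modulo each power of $(\varpi,v)$, so it extends continuously to $\Gamma$. We have lifted $M$ to a Wach module with elementary divisors $(1,1,\xi,\xi)$. Theorem \ref{thm:berger} now gives the required lift of $\rb$.
\end{proof}

The map $\varphi$ identifies $\overline{L}$ with $\varphi^*L/v\varphi^*L$. If the weights of $L$ lie in $[0,r]$, multiplication by $v^r$ maps $L$ into $\varphi^*L$, and so defines an endomorphism $V_r$ of $\overline{L}$. Explicitly,
\begin{equation} \label{eq:V}
v^ry = \sum_{i=0}^{p-1} v^i\varphi(x_i) \text{ with } x_i \in L \quad\Longrightarrow\quad V_r\overline{y} = \overline{x}_0.
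\end{equation}

\begin{proposition} \label{prop:height-p}
Let $L$ be a stable lattice with weights $(0,0,p,p)$.
\begin{enumerate}[(i)]
\item There is a constant $c \in \F_p$ such that $\Theta = cF\Theta V_p$.
\item If $\Theta = 0$, then $\rb$ is flat.
\end{enumerate}
\end{proposition}
\begin{proof}
The operator $\Theta$ is nilpotent by Lemma \ref{lem:sen}. We have $\Theta F = 0$ by \eqref{eq:commute}, and $V_pF = 0$ by \eqref{eq:V}.

Let $x \in \Fil L$. By Lemma \ref{lem:fil} we can write $\varphi x = v^{p-1}z$ with $z \in L$. Applying $\nabla$ gives $F\Theta\overline{x} = (\Theta-1)\overline{z}$. Since $\Theta - 1$ is invertible and $\Theta F = 0$, we get
\begin{equation} \label{eq:z}
\overline{z} = -F\Theta\overline{x}.
\end{equation}
So there is $y \in L$ with
\[
v^py = \varphi x + v^{p-1}\varphi(\nabla x),
\]
and $V_p\overline{y} = \overline{x}$. Apply $\nabla$ once more. Since $2p-2 \ge p+1$, we find
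\[
v^p\nabla y \equiv \big(\delta^{p-1} + \nabla(v^{p-1})\big)\varphi(\nabla x) \bmod v^{p+1}L.
\]
The terms of degree $p-1$ in the bracket cancel. Let $c$ be its coefficient of $v^p$. Then $\Theta\overline{y} = cF\Theta V_p\overline{y}$.

The images of these vectors $\overline{y}$ under $V_p$ fill the plane $\ker F$, while $V_p$ kills the plane $F(\overline{L})$. Hence they span $\overline{L}$ together with $F(\overline{L})$. Both sides of (i) vanish on $F(\overline{L})$, so (i) follows.

Suppose that $\Theta = 0$. Then $\Fil L$ is stable, and hence so is $M = v^{-1}\Fil L$. By \eqref{eq:z} we have $\varphi^*M \subseteq L$. The lattice $L$ has colength $2$ in $M$, so $\varphi^*L$ has colength $2p$ in both $\varphi^*M$ and $L$. Thus $\varphi^*M = L$. As $vM \subseteq L$, the weights of $M$ are $(0,0,1,1)$, and Proposition \ref{prop:height-one} applies.
\end{proof}

\section{Families of lattices} \label{sect:families}

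\subsection{Admissible lattices}
Suppose now that $\Db$ carries a perfect $\F((v))$-bilinear pairing with
\begin{equation} \label{eq:pairing}
\langle \varphi x, \varphi y\rangle = uv^{2p-1}\varphi\langle x,y\rangle, \qquad u \in \F[[v]]^\times.
\end{equation}
For a lattice $L$, put $L^\perp = \{y : \langle L,y\rangle \subseteq \F[[v]]\}$. If $L$ has weights $r_i$, then $L^\perp$ has weights $2p-1-r_i$. We use the same notation after extending coefficients.

\begin{definition} \label{def:adm}
Let $B$ be a finite $\F$-algebra. A lattice $N \subseteq \Db\otimes B$ is \emph{admissible} if:
\begin{enumerate}[(i)]
\item $v^{2p-1}N \subseteq \varphi^*N \subseteq N$, and the matrix $\Phi$ of $\varphi$ satisfies $\det\Phi \in v^{4p-2}B[[v]]^\times$ and $\wedge^2\Phi \equiv 0 \bmod v$;
\item $N$ is stable, and $P_N(X) = X^2(X-1)^2$ in $B[X]$;
\item $N = N^\perp$.
\end{enumerate}
It is \emph{constant} if it equals $L \otimes B$ for a lattice $L \subseteq \Db$. An admissible lattice over $\F$ is \emph{non-ordinary} if $F$ is nilpotent on $\overline{N}$.
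\end{definition}

For an admissible lattice over $\F$, the operator $F$ has rank at most one. So the lattice is non-ordinary exactly when $\tr F = 0$. By \eqref{eq:V} and \eqref{eq:pairing} we have $\langle Fx,y\rangle = u(0)\langle x, V_{2p-1}y\rangle$ on $\overline{N}$. Hence $V_{2p-1}$ is then nilpotent as well.

\begin{theorem} \label{thm:two-lattices}
Let $B$ be $\F\times\F$ or $\F[\epsilon]/(\epsilon^2)$. Suppose that $\Db\otimes B$ contains a non-constant admissible lattice $N$, one of whose fibres over $\F$ is non-ordinary. Then $\rb$ is flat.
\end{theorem}

We first attach two lattices in $\Db$ to $N$. Write $B = \F \oplus \F e$ with $e^2 = se$ and $s \in \{0,1\}$. Put
\[
N_- = N \cap \Db, \qquad N_+ = \{y \in \Db : x+ey \in N \text{ for some } x \in \Db\}.
\]
If $x+ey \in N$, then $e(x+sy) \in N$, and so $x \in N_+$. Therefore
\[
N_-\otimes B \subseteq N \subseteq N_+\otimes B.
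\]
Clearly $N_-$ is the largest and $N_+$ the smallest lattice with this property. Since $N = N^\perp$, it follows that $N_- = N_+^\perp$.

Each fibre of $N$ is self-dual and lies between $N_-$ and $N_+$. So if $N_-$ has colength $2j$ in $N_+$, then each fibre has colength $j$ in $N_+$. We have $j \ge 1$ because $N$ is not constant.

\begin{lemma} \label{lem:plus}
The lattices $N_\pm$ are stable, and $vN_+ \subseteq N_-$. Moreover, one of the following holds:
\begin{enumerate}[(i)]
\item $j = 2$, and $N_+$ has weights $(0,0,p,p)$;
\item $j = 1$, and $N_+$ has weights $(0,0,p,2p-1)$ or $(0,p-1,p,p)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The map $x+ey \mapsto y$ gives an exact sequence of free $\F[[v]]$-modules
\[
0 \longrightarrow N_- \longrightarrow N \longrightarrow N_+ \longrightarrow 0
\]
compatible with $\varphi$ and $\nabla$. So $N_\pm$ are stable, the weights of $N_+$ lie in $[0,2p-1]$, and $P_{N_-}P_{N_+} = X^4(X-1)^4$.

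Write $P_{N_+} = X^{4-b}(X-1)^b$. By Lemma \ref{lem:sen}, exactly $b$ weights of $N_+$ lie in $\{p-1,2p-1\}$, and the others lie in $\{0,p\}$. By \eqref{eq:sum}, their sum is $4p-2-(p-1)j$. Reducing modulo $p$ gives $b+j \equiv 2$. The sum is also at least $b(p-1)$, which gives $b+j \le 4$. Since $p \ge 5$, we conclude that $b+j = 2$. This leaves only the listed weights.

Let $W = N_+/N_-$. We now know that $P_{N_\pm} = X^{2\pm j}(X-1)^{2\mp j}$, so Lemma \ref{lem:modify} reads
\[
P_W(X)(X-1)^{2j} = X^{2j}P_W(X-1).
\]
As $P_W$ has degree $2j$, it equals $X^{2j}$. Thus $\nabla$ is nilpotent on $W$. Multiplication by $v$ maps $W/vW$ onto $vW/v^2W$ and raises the eigenvalues of $\nabla$ by one. Hence $vW/v^2W = 0$, and so $vW = 0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:two-lattices}}

\subsubsection{The case $j=2$}
Let $N_1$ be a non-ordinary fibre of $N$, and put $H = N_1/vN_+ \subseteq \overline{N}_+$. This subspace is stable under $F$ and $\Theta$. It is a quotient of $\overline{N}_1$, so $F$ is nilpotent on it.

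Multiplication by $v$ induces a map $\iota : \overline{N}_+ \to \overline{N}_1$ with kernel $H$. If $v^py = \sum v^i\varphi(x_i)$ with $y, x_i \in N_+$, then $v^{2p-1}(vy) = \sum v^i\varphi(vx_i)$. By \eqref{eq:V}, this says that $V_{2p-1}\iota = \iota V_p$. Since $V_{2p-1}$ is nilpotent on $\overline{N}_1$, we get $V_p^k(\overline{N}_+) \subseteq H$ for large $k$. Iterating Proposition \ref{prop:height-p}(i) for $L = N_+$ now gives
\[
\Theta = c^kF^k\Theta V_p^k = 0.
\]
So $\rb$ is flat by Proposition \ref{prop:height-p}(ii).

\subsubsection{The case $j=1$}
The quotient $(N_+\otimes B)/N$ is killed by $v$. It is free of rank one over $B$, because each fibre of $N$ injects into $N_+$ with colength one. Let $\nabla$ act on it by $\beta \in B$. Lemma \ref{lem:modify} gives
\[
(X-\beta)X^2(X-1)^2 = X^3(X-1)(X-1-\beta).
\]
Cancelling $X^2(X-1)$ and comparing constant terms shows that $\beta = 0$. Hence $\nabla N_+ \subseteq N \cap \Db = N_-$. Using Lemma \ref{lem:modify} again, we obtain:
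\begin{equation} \label{eq:between}
\text{every lattice } N_- \subsetneq L \subsetneq N_+ \text{ is stable, with } P_L = X^2(X-1)^2.
\end{equation}

Suppose first that $N_+$ has weights $(0,0,p,2p-1)$. Then $F$ has rank two on $\overline{N}_+$. Let $\eta_1, \eta_2$ be linear forms that cut out $\ker F$. The image of $N$ in $\overline{N}_+\otimes B$ is the kernel of a surjective $B$-linear form $\eta$. By Definition \ref{def:adm}(i), $\wedge^2F$ vanishes on $\wedge^2\ker\eta$. This means that $\eta_1\wedge\eta_2\wedge\eta = 0$, so $\eta$ vanishes on $\ker F$. Hence $\Fil N_+ \subseteq N_-$, and equality holds because both have colength two. By Lemma \ref{lem:fil},
\[
\varphi(N_-) \subseteq v^{p-1}N_+ \subseteq vN_-.
\]
But $N_- = N_+^\perp$ has a weight equal to zero. This is a contradiction.

So $N_+$ has weights $(0,p-1,p,p)$. All weights of $N_-$ are then positive, so $L = \Fil N_+$ contains $N_-$. It has colength one in $N_+$, and therefore \eqref{eq:between} applies to it. By Lemma \ref{lem:sen}, two weights of $L$ are congruent to $0$ and two are congruent to $-1$ modulo $p$. They are all positive, since $\varphi(L) \subseteq v^{p-1}N_+ \subseteq vL$ by Lemma \ref{lem:fil}. Their sum is $4p-2$ by \eqref{eq:sum}. Thus they are $(p-1,p-1,p,p)$. The stable lattice $v^{-1}L$ has weights $(0,0,1,1)$, and $\rb$ is flat by Proposition \ref{prop:height-one}. \qed

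\subsection{The trace of Frobenius}
We can now prove the local theorem. The descent argument in its proof is a concrete substitute for Kisin's moduli spaces of lattices of bounded height \cite{Kis}.

\begin{theorem} \label{thm:local}
Let $R$ be a local $\cO$-subalgebra of finite index in a finite product $\widetilde{R} = \prod_x \cO$. Let $\rho : G_{\Qp} \to \GL_4(R)$ be a continuous representation with reduction $\rb$. Assume that:
\begin{enumerate}[(i)]
\item $\rho \cong \rho^\vee\otimes\psi\chi^{1-2p}$ for an unramified character $\psi$ with values in $R^\times$;
\item each specialization $\rho_x$ is crystalline with Hodge--Tate weights $(0,p-1,p,2p-1)$.
\end{enumerate}
Put $t_x = \tr(\varphi \mid \Dcris(\rho_x))$ and $t = (t_x)_x \in \widetilde{R}$. If $t \notin R$ and some $t_x$ is not a unit, then $\rb$ is flat.
\end{theorem}

\begin{proof}
Let $D = D(\rho)$, and let $N_x \subseteq D(\rho_x)$ be the Wach module. Since $\psi$ is unramified, $D(\psi)$ has a $\Gamma$-invariant basis on which $\varphi$ acts by a unit of $R$. Multiplying it by a basis of the Wach module of $\chi^{1-2p}$ trivializes $D(\psi\chi^{1-2p})$. Then (i) gives a perfect pairing $D \times D \to \cE_R$ whose reduction satisfies \eqref{eq:pairing}. The dual lattice of $N_x$ is again a Wach module, so $N_x$ is self-dual by uniqueness.

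Call a ring $A$ with $R \subseteq A \subseteq \widetilde{R}$ \emph{sufficient} if $D\otimes_RA$ has a basis that specializes to a basis of $N_x$ for every $x$. The ring $\widetilde{R}$ is sufficient. Given such a basis, let $\Phi$ and $G$ be the matrices of $\varphi$ and $\gamma$, and let $J$ be the matrix of the pairing. Consider
\[
\Phi, \quad \xi^{2p-1}\Phi^{-1}, \quad (\xi^{2-4p}\det\Phi)^{\pm1}, \quad \xi^{-1}\wedge^2\Phi, \quad J^{\pm1}, \quad G_1 = v^{-1}(G-1).
\]
By Theorem \ref{thm:berger}, and because $\cO[[v]][1/p] \cap \cE_\cO = \cO[[v]]$, all their entries lie in
\[
\cE_A \cap \widetilde{R}[[v]] = A[[v]].
\]
In particular $t = \tr\Phi(0)$ lies in $A$.

By Theorem \ref{thm:berger}(iii), the characteristic polynomial of $G_1$ modulo $\xi$ is
\[
\prod_i \Big(X - \frac{1-(1+p)^{-h_i}}{p}\Big) \equiv \prod_i (X-h_i) \bmod p.
\]
Let $B$ be a quotient of $A/\m_RA$, and let $N_B \subseteq \Db\otimes B$ be the span of our basis. By \eqref{eq:delta}, the operator $\Theta$ of $N_B$ is the reduction of $-G_1$. Its characteristic polynomial is therefore $\prod(X+h_i) = X^2(X-1)^2$. Thus $N_B$ is admissible. Each of its fibres is one of the lattices $N_x/\varpi$, and $N_x/\varpi$ is non-ordinary exactly when $t_x$ is not a unit.

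Suppose that $t_x$ is not a unit and that $t_y$ is a unit. Then $N_x/\varpi \ne N_y/\varpi$, and Theorem \ref{thm:two-lattices} applies to their product over $\F\times\F$.

We may therefore assume that every $N_x/\varpi$ is non-ordinary. Choose a minimal sufficient ring $A$. Since $t \in A$, we have $A \neq R$, so $\dim_\F A/\m_RA \ge 2$ by Nakayama's lemma. All residue fields of $A$ equal $\F$. Hence $A/\m_RA$ has a quotient $B$ isomorphic to $\F\times\F$ or $\F[\epsilon]/(\epsilon^2)$. By Theorem \ref{thm:two-lattices}, it is enough to show that $N_B$ is not constant.

Suppose that it is. The map $\GL_4(A[[v]]) \to \GL_4(B[[v]])$ is surjective, so we can change our basis so that its image in $\Db\otimes B$ lies in $\Db$. Let $A' \subsetneq A$ be the preimage of $\F \subseteq B$, which contains $R$. The matrix expressing the new basis in terms of a basis of $D$ has entries in $\cE_{A'}$. Its determinant is a unit of $\cE_A$, and hence of $\cE_{A'}$, because $\cE_A$ is finite over $\cE_{A'}$. So $A'$ is sufficient. This contradicts the choice of $A$.
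\end{proof}

\section{Siegel modular forms} \label{sect:siegel}

\subsection{Fourier expansions}
Assume that $\cO$ contains the $n$-th roots of unity. Let $Y/\cO$ be the moduli scheme of principally polarized abelian surfaces with a symplectic similitude level $n$ structure. Let $\lambda$ be the determinant of its Hodge bundle. A modular form of weight $w$ over an $\cO$-algebra $A$ is an element of $H^0(Y_A,\lambda^w)$. We refer to \cite[Chapter V]{FC} for the Koecher principle, the $q$-expansion principle and the minimal compactification.

Put $G_n = \GSp_4(\Z/n\Z)$, so that $Y(\C) = \Sp_4(\Z)\backslash(\mathbb{H}_2\times G_n)$. A form $f$ has one Fourier expansion for each $g \in G_n$. We collect them into a single series
\[
f = \sum_Q a_f(Q)q^Q, \qquad a_f(Q) \in A^{G_n}.
\]
Here $Q = Q_1x^2+Q_2xy+Q_3y^2$ runs over the positive semi-definite forms with $Q_i \in \frac1n\Z$, and $\disc Q = Q_2^2-4Q_1Q_3$. Over $\C$ we have $q^Q = \exp 2\pi i(Q_1z_1+Q_2z_2+Q_3z_3)$, where $z = \left(\begin{smallmatrix} z_1 & z_2 \\ z_2 & z_3\end{smallmatrix}\right)$.

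The space $S_w(A)$ of cusp forms consists of the forms supported on definite $Q$. The Hasse invariant has weight $p-1$ and expansion $1$. Identifying forms with their expansions, we therefore have $S_2(\F) \subseteq S_{p+1}(\F)$.

\begin{theorem}[{Stroh \cite[Th\'eor\`eme 1.1]{Str}}] \label{thm:lift}
For $w \ge 4$ we have $S_w(\cO)\otimes_\cO\F = S_w(\F)$.
\end{theorem}

Forms of weight two can be lifted if we allow poles.

\begin{lemma} \label{lem:mero}
Let $f \in S_2(\F)$, and let $\Sigma$ be a finite set of points of the scheme $Y_\F$. There are forms $F_1, F_2$ over $\cO$, of weights $w+2$ and $w$, such that $\overline{F}_1 = f\overline{F}_2$, and $F_2$ is invertible at $\Sigma$ and has unit constant terms. In particular, the expansion of $F_1/F_2$ is integral and reduces to that of $f$.
\end{lemma}
\begin{proof}
The bundle $\lambda$ is ample on the minimal compactification. So for a suitable large $w$ there is a form $F_2$ that is invertible at $\Sigma$ and at the zero-dimensional cusps. Lift $f\overline{F}_2$ using Theorem \ref{thm:lift}.
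\end{proof}

\subsection{Hecke operators} \label{sect:hecke}
Let $m = \left(\begin{smallmatrix} A & B \\ C & D\end{smallmatrix}\right)$ be an integral symplectic similitude whose multiplier $\nu > 0$ is prime to $n$. We use the classical normalization
\[
(f|_wm)(z,g) = \nu^{2w-3}\det(Cz+D)^{-w}f(mz,mg).
\]
For a prime $\ell \nmid n$, let $T_\ell$, $T_{\ell,1}$ and $T_{\ell,0}$ be the operators attached to the double cosets of $\diag(1,1,\ell,\ell)$, $\diag(1,\ell,\ell^2,\ell)$ and the scalar $\ell$. Then $T_{\ell,0} = \ell^{2w-6}\langle\ell\rangle$, where $(\langle\ell\rangle f)(z,g) = f(z,\ell g)$. The Hecke polynomial is
\[
H_\ell(X) = X^4 - T_\ell X^3 + \big(\ell T_{\ell,1} + (\ell^3+\ell)T_{\ell,0}\big)X^2 - \ell^3T_{\ell,0}T_\ell X + \ell^6T_{\ell,0}^2.
\]
Let $\mathbf{T}$ be the polynomial $\cO$-algebra on these operators for $\ell \nmid np$. Its action on expansions modulo $\varpi$ depends only on $w$ modulo $p-1$. So the inclusion $S_2(\F) \subseteq S_{p+1}(\F)$ is $\mathbf{T}$-equivariant.

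\subsubsection{The operators at $p$}
Let $[D,\nu]$ be the following operator on expansions: substitute $(mz,mg)$ for $(z,g)$, where $m = \diag(\nu\,{}^tD^{-1},D)$, and discard the terms whose exponent is not $p$-integral. Put
\[
U = [p,p], \qquad Z = \sum_D [D,p], \qquad Z' = \sum_D [D,p^2],
\]
where $D$ runs over the $p+1$ classes of integral matrices of determinant $p$. Then $UZ = \sum_D[pD,p^2]$, and $Uf$ involves only the coefficients $a_f(pQ)$.

Let $i(Q)$ be the number of zeros of $Q$ in $\mathbb{P}^1(\F_p)$. Let $\Xi$ be the operator that multiplies $a_f(Q)$ by $i(Q)-1$. Note that
\[
i(Q) - 1 \equiv \Big(\frac{\disc Q}{p}\Big) \bmod p.
\]
In weight $w$ we have
\begin{align}
T_p &= U + p^{w-2}Z + p^{2w-3}[1,p], \label{eq:Tp} \\
T_{p,1} &= p^{w-3}UZ + p^{2w-6}\langle p\rangle(p\,\Xi-1) + p^{3w-6}Z'. \label{eq:Tp1}
\end{align}

To see this, use the standard block upper triangular coset representatives, chosen with $B \equiv 0 \bmod n$. For $T_p$, the lower right blocks $p$, $D$ and $1$ occur with $p^3$, $p$ and $1$ choices of $B$. For $T_{p,1}$, the blocks $pD$ and $D$ occur with $p^3$ choices and one choice. In each case the sum over $B$ discards the non-integral exponents. The remaining cosets for $T_{p,1}$ have lower right block $p$, with $B$ symmetric of rank one modulo $p$. They contribute the character sum $p\,i(Q)-(p+1)$.

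By \eqref{eq:Tp}, $T_p$ preserves $S_{p+1}(\cO)$. By Theorem \ref{thm:lift}, it induces the operator $U$ on $S_{p+1}(\F)$, which therefore commutes with $\mathbf{T}$.

\subsubsection{Weight two}
In weight two, put $T_p' = p(T_{p,1}+T_{p,0})$. By \eqref{eq:Tp} and \eqref{eq:Tp1}, both $T_p$ and $T_p'$ preserve integral expansions, and
\begin{equation} \label{eq:wt-two}
T_p \equiv U+Z, \qquad T_p' \equiv UZ + \langle p\rangle\Xi \pmod p.
\end{equation}
The following lemma is known from \cite{CG20} and \cite[\S7]{Pil}. We give a proof in our normalization.

\begin{lemma} \label{lem:integral}
The operators \eqref{eq:wt-two} preserve $S_2(\F)$ and commute with $\mathbf{T}$.
\end{lemma}
\begin{proof}
Let $\mathcal{T}$ be $T_p$ or $T_p'$, let $f \in S_2(\F)$, and let $x \in Y_\F$ be a point of codimension one. The locus of $p$-rank zero has codimension two. So the local-local part of the $p$-divisible group at a geometric point over $x$ has dimension at most one, and the abelian surface has only finitely many subgroup schemes of order dividing $p^4$. Hence the set $\Sigma$ of points reached from $x$ by isogenies of degree dividing $p^4$ is finite. Choose $h = F_1/F_2$ for this set as in Lemma \ref{lem:mero}.

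We view $\mathcal{T}h$ as a rational section of $\lambda^2$ on $Y$. A horizontal component of its polar divisor consists of points that are isogenous, by such an isogeny, to zeros of $F_2$. Isogenies extend under specialization, and $F_2$ is invertible at $\Sigma$. So no such component contains $x$.

Write $\mathcal{T}h = F_1'/F_2'$, where $F_2'$ is a form over $\cO$ that is non-zero on every component of $Y_\F$, and $F_1'$ is a form over $E$. The expansion of $\mathcal{T}h$ is obtained by applying $\mathcal{T}$ formally to that of $h$, as one sees by clearing the denominators $F_2|m$. It is therefore integral. So $F_1'$ is defined over $\cO$, and $\mathcal{T}h$ has no vertical pole.

Thus $\mathcal{T}h$ is regular at $x$. Its reduction is a rational section on $Y_\F$ with expansion $\mathcal{T}f$, so it does not depend on $x$. This section is regular in codimension one, and hence everywhere. Its expansion shows that it is cuspidal. Finally, $\mathcal{T}$ commutes with $\mathbf{T}$ on $h$, and so it does on $f$.
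\end{proof}

\subsection{Tripling}
The next lemma is equivalent to the injectivity of the theta operator in weight two, for which see \cite{Yam, CG20}. We deduce it from the theory of elliptic modular forms.

\begin{lemma} \label{lem:theta}
If $f \in S_2(\F)$ is non-zero, then $\Xi f \ne 0$.
\end{lemma}
\begin{proof}
Suppose that $a_f(Q) = 0$ whenever $p \nmid \disc Q$. Fix $g \in G_n$ at which the expansion of $f$ is non-zero, and write $a(Q)$ for its coefficients.

For $c \in \Z_{(p)}$, consider the locus $z_2 = c$ in $\mathbb{H}_2\times\{g\}$. It parametrizes surfaces with a prime-to-$p$ isogeny to a product of elliptic curves. After enlarging $\cO$, it therefore defines a map $\sigma : \mathcal{C}\times\mathcal{C} \to Y$, where $\mathcal{C}/\cO$ is a connected modular curve of level prime to $p$. Put $\zeta = \exp(2\pi ic/n)$. Then $f_0 = \sigma^*f$ is a form of weight $(2,2)$, holomorphic at the cusps, with expansion
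\[
f_0 = \sum_Q a(Q)\zeta^{nQ_2}q_1^{Q_1}q_3^{Q_3}.
\]
Each coefficient is a Laurent polynomial in $\zeta$, so we can choose $c$ with $f_0 \ne 0$.

We claim that
\[
f_2 = \sum_Q (Q_2^2-Q_1Q_3)\,a(Q)\zeta^{nQ_2}q_1^{Q_1}q_3^{Q_3}
\]
is a regular form of weight $(4,4)$ on $(\mathcal{C}\times\mathcal{C})_\F$. Let $\mathcal{D}$ be the operator $(2\pi i)^{-2}(\partial_{z_2}^2-\partial_{z_1}\partial_{z_3})$, followed by restriction to $z_2=c$. It takes weight $2$ to weight $(4,4)$, by the formula for the second development coefficient in \cite[\S3]{EZ}, applied in each variable. Given a point $y$ of $(\mathcal{C}\times\mathcal{C})_\F$, apply Lemma \ref{lem:mero} with $\Sigma = \{\sigma(y)\}$. Then $(\sigma^*F_2)^3\,\mathcal{D}(F_1/F_2)$ is a holomorphic form with integral expansion, and it reduces to $(\sigma^*\overline{F}_2)^3f_2$. So $f_2$ is regular at $y$, which proves the claim.

By assumption, $Q_2^2 \equiv 4Q_1Q_3 \bmod p$ whenever $a(Q) \neq 0$. Write $f_0 = \sum g_i\otimes h_i$, where the $g_i$ and the $h_i$ are linearly independent families of forms of weight two. Then
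\[
f_2 = 3\sum_i \theta g_i\otimes\theta h_i, \qquad \theta = q\,\frac{d}{dq}.
\]
A non-zero form $h$ of weight two is not divisible by the Hasse invariant, since $2 < p-1$. By \cite{Kat}, $\theta h$ then has filtration $p+3$. In other words, as a rational form of weight four, $\theta h$ has a pole at a supersingular point. In particular the $\theta h_i$ are linearly independent. The regularity of $f_2$ now forces every $\theta g_i$ to be regular, which is a contradiction.
\end{proof}

\begin{proposition} \label{prop:tripling}
Let $\m$ be a maximal ideal of $\mathbf{T}$ with residue field $\F$, and let $f \in S_2(\F)[\m]$ be non-zero. Then
\begin{equation} \label{eq:tripling}
\langle p\rangle\Xi f = U^2f - UT_pf + T_p'f.
\end{equation}
Moreover, $\Xi f$ is a non-zero element of $S_{p+1}(\F)[\m]$, and $U\Xi f = 0$.
\end{proposition}
\begin{proof}
Eliminating $Z$ from \eqref{eq:wt-two} gives \eqref{eq:tripling}. By Lemma \ref{lem:integral}, each term on the right lies in $S_{p+1}(\F)[\m]$. We have $\langle p\rangle = \langle\ell\rangle$ for any prime $\ell \equiv p \bmod n$, so $\langle p\rangle$ acts on $f$, and hence on $\Xi f$, by a non-zero scalar. Thus $\Xi f \in S_{p+1}(\F)[\m]$, and it is non-zero by Lemma \ref{lem:theta}. It is killed by $U$ because $p$ divides $\disc(pQ)$.
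\end{proof}

\section{Finite flatness} \label{sect:main}

\subsection{Galois representations in regular weight}

\begin{theorem}[{\cite{Wei}, \cite[\S3]{Mok}}] \label{thm:galois}
Let $w \ge 3$, and let $h \in S_w(\overline{\Q}_p)$ be an eigenvector for the Hecke operators at all primes not dividing $n$. There is a semisimple representation $\rho_h : G_\Q \to \GL_4(\overline{\Q}_p)$ that is unramified at each $\ell \nmid np$, with characteristic polynomial of Frobenius $H_\ell(X)$. If $\rho_h$ is irreducible, then it is crystalline at $p$ with Hodge--Tate weights $(0,w-2,w-1,2w-3)$, and $\varphi$ acts on $\Dcris(\rho_h)$ with characteristic polynomial $H_p(X)$.
\end{theorem}

Let $f \in S_2(\F)$ be an eigenform, with maximal ideal $\m \subseteq \mathbf{T}$. By Theorem \ref{thm:lift}, the module $S_{p+1}(\cO)_\m$ is non-zero. The representation $\rb_f$ is the semisimplified reduction of $\rho_h$, for any eigenvector $h$ in this module.

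\subsection{The main theorem}

\begin{theorem} \label{thm:main}
Let $p \ge 5$, and let $f \in S_2(\Fpb)$ be an eigenform of level prime to $p$ with $\rb_f$ irreducible. Assume one of the following:
\begin{enumerate}[(i)]
\item $T_p'^2f \ne \langle p\rangle^2f$, which holds whenever $f$ is non-ordinary;
\item $a_f(Q) \ne 0$ for some $Q$ with $p \mid \disc Q$;
\item the eigensystem of $f$ occurs in $S_{p+1}(\Fpb)$ with a non-zero eigenvalue of $U$.
\end{enumerate}
Then $\rb_f|_{G_{\Qp}}$ has a crystalline lift with Hodge--Tate weights $(0,0,1,1)$. In particular, $\rb_f^\vee$ is finite flat at $p$.
\end{theorem}

\begin{proof}
Let $R$ be the image of $\mathbf{T}$ in $\End(S_{p+1}(\cO)_\m)$, which is a local ring. The Hecke operators away from $n$ commute and are normal for the Petersson product. So after enlarging $E$, the ring $R$ has finite index in a product $\widetilde{R}$ of copies of $\cO$.

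Since $\rb_f$ is absolutely irreducible, the representations of Theorem \ref{thm:galois} glue to $\rho : G_\Q \to \GL_4(R)$, and $\rho$ is determined by its trace \cite{Car}. The symmetry of the polynomials $H_\ell$ then gives
\[
\rho \cong \rho^\vee\otimes\psi\chi^{1-2p},
\]
where $\psi$ is the character of conductor dividing $n$ given by the diamond operators. Thus $\rho|_{G_{\Qp}}$ satisfies assumptions (i) and (ii) of Theorem \ref{thm:local}. By Theorem \ref{thm:galois}, $T_p$ acts on $S_{p+1}(\cO)_\m$ through the element $t \in \widetilde{R}$ defined there. By Proposition \ref{prop:tripling}, $T_p$ has a kernel modulo $\varpi$, so some $t_x$ is not a unit.

Suppose that $\rb_f|_{G_{\Qp}}$ is not flat. Theorem \ref{thm:local} shows that $t \in R$. As $t$ is not a unit, it lies in the maximal ideal of $R$. Hence $U = 0$ on $S_{p+1}(\F)[\m]$, and (iii) fails.

Equation \eqref{eq:tripling} now says that $\langle p\rangle\Xi = T_p'$ on $S_2(\F)[\m]$. In particular $\Xi$ preserves this space, and it is injective on it by Lemma \ref{lem:theta}. Since $\Xi^3 = \Xi$ modulo $p$, we get $\Xi^2f = f$. This means that $a_f(Q) = 0$ whenever $p \mid \disc Q$, so (ii) fails. It also gives $T_p'^2f = \langle p\rangle^2f$, so (i) fails. This contradicts our assumption.
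\end{proof}

\begin{thebibliography}{BCGP21}

\bibitem[Ber04]{Ber04} L.~Berger, \emph{Limites de repr\'esentations cristallines}, Compos. Math. \textbf{140} (2004).

\bibitem[Ber12]{Ber12} L.~Berger, \emph{Local constancy for the reduction mod $p$ of $2$-dimensional crystalline representations}, Bull. Lond. Math. Soc. \textbf{44} (2012).

\bibitem[BGK26]{BGK} B.~Bhatt, T.~Gee and M.~Kisin, \emph{Reduction modulo $p$ of crystalline Galois representations via $\mu_p$-equivariance}, arXiv:2607.08660.

\bibitem[BCGP21]{BCGP} G.~Boxer, F.~Calegari, T.~Gee and V.~Pilloni, \emph{Abelian surfaces over totally real fields are potentially modular}, Publ. Math. IH\'ES \textbf{134} (2021).

\bibitem[Bre00]{Bre} C.~Breuil, \emph{Groupes $p$-divisibles, groupes finis et modules filtr\'es}, Ann. of Math. \textbf{152} (2000).

\bibitem[CG18]{CG18} F.~Calegari and D.~Geraghty, \emph{Modularity lifting beyond the Taylor--Wiles method}, Invent. Math. \textbf{211} (2018).

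\bibitem[CG20]{CG20} F.~Calegari and D.~Geraghty, \emph{Minimal modularity lifting for nonregular symplectic representations}, Duke Math. J. \textbf{169} (2020).

\bibitem[Car94]{Car} H.~Carayol, \emph{Formes modulaires et repr\'esentations galoisiennes \`a valeurs dans un anneau local complet}, Contemp. Math. \textbf{165} (1994).

\bibitem[DS23]{DS} F.~Diamond and S.~Sasaki, \emph{A Serre weight conjecture for geometric Hilbert modular forms in characteristic $p$}, J. Eur. Math. Soc. \textbf{25} (2023).

\bibitem[Edi92]{Edi} B.~Edixhoven, \emph{The weight in Serre's conjectures on modular forms}, Invent. Math. \textbf{109} (1992).

\bibitem[EZ85]{EZ} M.~Eichler and D.~Zagier, \emph{The theory of Jacobi forms}, Birkh\"auser, 1985.

\bibitem[FC90]{FC} G.~Faltings and C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[Fon90]{Fon} J.-M.~Fontaine, \emph{Repr\'esentations $p$-adiques des corps locaux I}, The Grothendieck Festschrift II, Birkh\"auser, 1990.

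\bibitem[GL24]{GL} H.~Gao and T.~Liu, \emph{Integral filtered Sen theory and applications}, arXiv:2411.11084.

\bibitem[GT19]{GT} T.~Gee and O.~Ta\"ibi, \emph{Arthur's multiplicity formula for $\GSp_4$ and restriction to $\Sp_4$}, J. \'Ec. polytech. Math. \textbf{6} (2019).

\bibitem[KLS26]{KLS} K.~Kansal, B.~Levin and D.~Savitt, \emph{Towards mod $p$ local-global compatibility for partial weight one Hilbert modular forms}, arXiv:2612.24728.

\bibitem[Kat77]{Kat} N.~Katz, \emph{A result on modular forms in characteristic $p$}, Lecture Notes in Math. \textbf{601}, Springer, 1977.

\bibitem[Kis08]{Kis} M.~Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. \textbf{21} (2008).

\bibitem[Mok14]{Mok} C.~P.~Mok, \emph{Galois representations attached to automorphic forms on $\GL_2$ over CM fields}, Compos. Math. \textbf{150} (2014).

\bibitem[Pil20]{Pil} V.~Pilloni, \emph{Higher coherent cohomology and $p$-adic modular forms of singular weights}, Duke Math. J. \textbf{169} (2020).

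\bibitem[Str08]{Str} B.~Stroh, \emph{Rel\`evement de formes modulaires de Siegel}, arXiv:0812.3231.

\bibitem[Wac97]{Wac} N.~Wach, \emph{Repr\'esentations cristallines de torsion}, Compos. Math. \textbf{108} (1997).

\bibitem[Wei05]{Wei} R.~Weissauer, \emph{Four dimensional Galois representations}, Ast\'erisque \textbf{302} (2005).

\bibitem[Wie14]{Wie} G.~Wiese, \emph{On Galois representations of weight one}, Doc. Math. \textbf{19} (2014).

\bibitem[Yam14]{Yam} T.~Yamauchi, \emph{The weight reduction of mod $p$ Siegel modular forms for $\GSp_4$}, arXiv:1410.7894.

\end{thebibliography}

\end{document}
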